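\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Newt}{Newt}

\begin{document}

\title[Stable lattices and Kronecker's theorem]
{Stable lattices and a dimension-free form of Kronecker's theorem}
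\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a stable lattice in $\bR^n$, that is, a lattice of
determinant $1$ whose sublattices all have determinant at least $1$. We show
that each point of $\bR^n$ lies within distance $\sqrt{\pi e/2}<2.07$ of
$\Lambda$ for the maximum norm. The previous bound was $O(\sqrt{\log n})$.
It follows that transference from homogeneous to inhomogeneous approximation
holds with an absolute constant. In particular, the logarithmic factor can be
removed from the quantitative Kronecker theorem of Tur\'an, Gonek and
Montgomery. These results come from a general criterion, in terms of entropy,
for a convex set to meet every translate of a lattice. Its proof uses
singularities of Laurent polynomials and a fixed point argument.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In a paper of 1960 \cite{Tu}, P.~Tur\'an made Kronecker's approximation
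theorem quantitative. In the form later given to it by S.~M.~Gonek and
H.~L.~Montgomery \cite{GM}, the result concerns real numbers
$\lambda_1,\dots,\lambda_n$ such that
$|y_1\lambda_1+\cdots+y_n\lambda_n|\ge\delta$ for each non-zero $y\in\bZ^n$
with $\max|y_i|\le M$. If $M$ is at least about
$\epsilon^{-1}\log(n/\epsilon)$, then the points
$(t\lambda_1,\dots,t\lambda_n)$, with $t$ in any interval of length
$4/\delta$, are $\epsilon$-dense modulo $\bZ^n$ for the maximum norm. Simple
examples force $M$ to be of order $1/\epsilon$ at least. By work of Y.-G.~Chen
\cite{Ch}, this order suffices, on long intervals, if the $n$ errors only have
to be small in quadratic mean. The question remains whether $M$ must grow with
$n$ when all of them have to be small.

This is a question on lattices. Suppose that the dual of a lattice $\Lambda$
in $\bR^n$ has no non-zero point in $(-1,1)^n$. Is the covering radius of
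$\Lambda$ for the maximum norm bounded independently of $n$? The Gaussian
method of W.~Banaszczyk \cite{Ba95} gives $O(\log n)$. By a theorem of
J.~D.~Vaaler \cite{Va}, the hypothesis implies that all sublattices of the
dual have determinant at least $1$, and one may ask the same question under
this weaker condition. The main examples are then the stable lattices, whose
covering radii were related by U.~Shapira and B.~Weiss \cite{SW} to
Minkowski's problem on products of linear forms.

For this larger class, the reverse Minkowski theorem of O.~Regev and
N.~Stephens-Davidowitz \cite{RS} yields $O((\log n)^{3/2})$. The subspace
flatness inequality, which goes back to R.~Kannan and L.~Lov\'asz \cite{KL},
applies to any convex body. It was obtained with a power of $\log n$ by
V.~Reis and T.~Rothvoss \cite{RR}, and recently in \cite{Fl} with the factor
$O(\log n)$, which cannot be improved for general bodies. For the cube, the
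best estimate that we know of is due to B.~Letwin, V.~Reis and T.~Rothvoss
\cite[Theorem~1.2]{LRR}. They bound the covering radius in terms of the
Gaussian mean of the norm, and this gives $O(\sqrt{\log n})$.

The class also contains each lattice generated by vectors of Euclidean length
at most $1$. For those, the question is a version of the Koml\'os problem,
with integers in place of signs. There, Banaszczyk's bound $O(\sqrt{\log n})$
from \cite{Ba98} was replaced by a constant in the work of S.~Guo, E.~X.~Fang
and J.~Lu \cite{GFL}, who treat the generators one at a time. A stable
lattice, however, may have no non-zero vector shorter than a constant multiple
of $\sqrt n$.

In this paper, we answer the question for the whole class, with the bound
$\sqrt{\pi e/2}$. As a result, $M$ can be taken equal to $2.07/\epsilon$ in
Kronecker's theorem, for all $n$.

Several ideas in the proof come from elsewhere. As in \cite{GFL}, we use a
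density on the cube which varies slowly in every direction. We obtain lattice
points as exponents of a holomorphic function on an algebraic torus,
constructed from an isolated singularity as in the work of U.~Angehrn and
Y.-T.~Siu \cite{AS}. Orders of vanishing on a torus were related to the
geometry of numbers by F.~Ambro and A.~Ito \cite{AI}. Our singularities come
from the basis type divisors of K.~Fujita and Y.~Odaka \cite{FO}, for several
linear systems at once (compare \cite{Fu}). The use of bases adapted to two
filtrations is due to H.~Abban and Z.~Zhuang \cite{AZ}, and
Proposition~\ref{ext:prop:torus} is modelled on Zhuang's theorem on minimal
destabilizing centers \cite{Zh}. These tools give a singularity along a
subtorus. Our task is to reduce this subtorus to a point with no loss
depending on $n$. We do so by conditioning the density on suitable orthogonal
projections, which are selected by a fixed point theorem.

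\section{Definitions and main results}
\label{sec:dr}

\subsection{Lattices}
A \emph{lattice} is a discrete subgroup $\Lambda$ of a Euclidean space. Its
determinant $\det(\Lambda)$ is its covolume in the subspace $U$ that it spans,
with $\det(0)=1$. A subspace $W$ of $U$ is \emph{rational} if it is spanned by
$\Lambda_W=\Lambda\cap W$. We then denote by $\pi_W$ the orthogonal projection
on $W$, and we set
\[
 d(W)=\dim U-\dim W,\qquad \det(\Lambda/W)=\det(\Lambda)/\det(\Lambda_W).
\]
The exterior powers of $\Lambda$ are discrete, so only finitely many $W$ have
$\det(\Lambda_W)$ below a given bound. Thus, for $\Lambda\neq0$, we may define
\[
 \Delta(\Lambda)=\max_{W\neq U}\ \det(\Lambda/W)^{1/d(W)}.
\]
If $\Lambda^*$ denotes the dual of $\Lambda$ in $U$, then
$\det(\Lambda/W)^{-1}=\det(\Lambda^*\cap W^\perp)$. So $\Delta(\Lambda)\le1$
if and only if all sublattices of $\Lambda^*$ have determinant at least $1$.
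The lattice $\Lambda$ is \emph{stable} if $\det(\Lambda)=1$ and
$\det(\Lambda_W)\ge1$ for each rational $W$. In that case,
$\Delta(\Lambda)=1$.

\subsection{Entropy and Fisher information}
For a random vector $X$ with density $f$ in a Euclidean space, we write
$h(X)=-\int f\log f$. This is $0$ in dimension $0$. If $X$ is bounded and
$h(X)$ is finite, then the entropy $h(\pi_WX)$, computed in $W$, is finite for
each subspace $W$. The Shannon entropy of a discrete random variable is
denoted by $H$. If $f=\psi^2$ for a Lipschitz function $\psi$ with compact
support, we say that $X$ is \emph{regular}, and we put
\[
 I(X)=\max_{|\theta|=1}\ 4\int(\partial_\theta\psi)^2,
\]
where $|\theta|$ is the Euclidean norm. This is the largest eigenvalue of the
Fisher information matrix of $X$.

\subsection{Main results}
Throughout the paper, we write
\[
 \kappa=\sqrt{\pi e/2}=2.066\ldots
\]

\begin{theorem}
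\label{dr:thm:cube}
Let $\Lambda$ be a non-zero lattice in $\bR^n$, of any rank. For each point
$x$ in the span of $\Lambda$, there exists $u\in\Lambda$ such that
\[
 \max_{1\le i\le n}|x_i-u_i|\le\kappa\,\Delta(\Lambda).
\]
In particular, a stable lattice has covering radius at most $\kappa$ for the
maximum norm.
\end{theorem}

The lattice $\bZ^n$ shows that only the value of $\kappa$ can be improved. We
deduce the following transference theorem, where $\|\cdot\|$ is the distance
to a nearest integer.

\begin{theorem}
\label{dr:thm:Kr}
Let $(\theta_{ij})$ be a real $n\times\ell$ matrix, let $M_1,\dots,M_n>0$ and
let $\delta_1,\dots,\delta_\ell\in(0,1]$. Suppose that no non-zero
$y\in\bZ^n$ satisfies
\[
 |y_i|<M_i\quad(1\le i\le n),\qquad
 \Big\|\sum_i\theta_{ij}y_i\Big\|<\delta_j\quad(1\le j\le\ell).
\]
Then, for any $\alpha\in\bR^\ell$ and $\beta\in\bR^n$, there exists
$x\in\bZ^\ell$ with
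\[
 |x_j-\alpha_j|\le\frac{\kappa}{\delta_j}\quad(1\le j\le\ell),\qquad
 \Big\|\sum_j\theta_{ij}x_j-\beta_i\Big\|\le\frac{\kappa}{M_i}
 \quad(1\le i\le n).
\]
\end{theorem}

\begin{corollary}
\label{dr:cor}
Let $\lambda,\beta\in\bR^n$ and let $\delta,\epsilon_1,\dots,\epsilon_n>0$.
Suppose that $|y\cdot\lambda|\ge\delta$ for each non-zero $y\in\bZ^n$ with
$|y_i|<\kappa/\epsilon_i$ for all $i$. Then each closed interval of length
$2\kappa/\delta$ contains a number $t$ with
$\|t\lambda_i-\beta_i\|\le\epsilon_i$ for all $i$.
\end{corollary}

The only property of the cube that we need is that it carries a density with
small Fisher information, as the next statement shows.

\begin{theorem}
\label{dr:thm:Fisher}
Let $\Lambda$ be a lattice of rank $n\ge1$ in $\bR^n$ and let $X$ be a regular
random vector in $\bR^n$ with $I(X)\Delta(\Lambda)^2\le2\pi/e$. Then, for each
convex function $\Phi\colon\bR^n\to\bR$ and each $x\in\bR^n$, there exists
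$z\in x+\Lambda$ such that $\Phi(z)\le\bE\,\Phi(X)$.
\end{theorem}

This is in turn a special case of our most general result.

\begin{theorem}
\label{dr:thm:entropy}
Let $\Lambda$ be a lattice of rank $n\ge1$ in $\bR^n$ and let $X$ be a bounded
random vector in $\bR^n$ with a density and finite entropy. Suppose that
\begin{equation}
\label{dr:eq:entropy}
 h(X)-h(\pi_WX)\ge d(W)+\log\det(\Lambda/W)
\end{equation}
for each rational subspace $W\neq\bR^n$. Then the conclusion of
Theorem~\ref{dr:thm:Fisher} holds.
\end{theorem}

Section~\ref{sec:link} explains how a singularity on a torus produces lattice
points. Sections~\ref{sec:ext} and~\ref{sec:ineq} study the singularities
attached to a family of finite subsets of $\Lambda$.
Theorem~\ref{dr:thm:entropy} is proved in Section~\ref{sec:proof}, and the
other statements are derived from it in Section~\ref{sec:other}. The constants
are discussed in Section~\ref{sec:fin}.

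\section{Link with singularities on a torus}
\label{sec:link}

From here to the end of Section~\ref{sec:proof}, we fix a lattice $\Lambda$ of
rank $n\ge1$ in $\bR^n$.

\subsection{Main definitions}
Let $T=\Hom(\Lambda,\bC^*)$, with neutral element $1$. Each $u\in\Lambda$
defines a character $\chi^u$ of $T$, and these form a basis of the ring
$\bC[T]$ of regular functions. For a non-zero $f=\sum a_u\chi^u$ in $\bC[T]$,
we denote by $\Newt(f)$ the convex hull of the points $u$ with $a_u\neq0$.

A \emph{divisor over $T$} is a prime divisor $E$ on a smooth variety $Y$ with
a proper birational morphism $Y\to T$. It defines a valuation $\ord_E$ on
$\bC[T]$. Its \emph{center} is its image in $T$, and its \emph{log
discrepancy} is $A(E)=1+\ord_E(K_{Y/T})\ge1$ (see \cite[\S2.3]{KM}).

For a rational subspace $W$, we put $T_W=\Hom(\Lambda_W,\bC^*)$ and we denote
by $G_W$ the kernel of the restriction map $T\to T_W$. Then $W\mapsto G_W$ is
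an inclusion reversing bijection onto the set of subtori of $T$, and
$\dim G_W=d(W)$. A decomposition $\Lambda=\Lambda_W\oplus\Lambda'$ identifies
$T$ with $T_W\times G_W$. If $E$ is a divisor over $T_W$, then $E\times G_W$
is a divisor over $T$ with the same log discrepancy, and
\begin{equation}
\label{link:eq:product}
 \ord_{E\times G_W}\Big(\sum_{y\in\Lambda'}f_y\chi^y\Big)
 =\min_y\ \ord_E(f_y)\qquad(f_y\in\bC[T_W]).
\end{equation}

\begin{definition}
A \emph{potential} on $T$ is a finite sum $\varphi=\sum c_j\log|f_j|$ with
real $c_j\ge0$ and non-zero $f_j\in\bC[T]$. We set
\[
 \ord_E(\varphi)=\sum c_j\ord_E(f_j),\qquad
 \Newt(\varphi)=\sum c_j\Newt(f_j).
\]
We say that $\varphi$ is \emph{log canonical} if $\ord_E(\varphi)\le A(E)$ for
each divisor $E$ over $T$. The centers of the divisors $E$ for which equality
holds are then called the \emph{centers} of $\varphi$.
\end{definition}

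We also need sums $\varphi=\sum c_j\log|\ga_j|$, where the $\ga_j$ are
non-zero ideals of $\bC[T]$ and $|\ga_j|$ is the Euclidean norm of a finite
list of generators. We define $\ord_E(\varphi)$ in the same way. For $t\in T$,
we denote by $\gamma_t(\varphi)$ the supremum of $\ord_E(\varphi)/A(E)$ over
the divisors $E$ whose center contains $t$. We use four known facts.

\begin{itemize}
\item[(F1)] If $\gamma_t(\varphi)>0$, this supremum is attained by one of the
finitely many components of the zero divisor of $\prod\ga_j$ on any given log
resolution of that ideal. The function $e^{-2\varphi}$ is integrable near $t$
if and only if $\gamma_t(\varphi)<1$. See \cite[\S2.3]{KM} and
\cite[\S1]{DK}.
\smallskip
\item[(F2)] If such sums $\varphi_s$ converge to $\varphi_0$ in
$L^1_{\mathrm{loc}}$ as $s\to0$, then
$\gamma_t(\varphi_0)\ge\limsup\gamma_t(\varphi_s)$. See
\cite[Theorem~0.2]{DK}.
\smallskip
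\item[(F3)] Each irreducible component of the intersection of two centers of a
log canonical potential is a center of that potential. See
\cite[Proposition~1.5]{Ka} and, for real coefficients,
\cite[Theorem~9.1]{Fj}.
\smallskip
\item[(F4)] Let $\varphi$ be the sum of a plurisubharmonic function and of a
smooth strictly plurisubharmonic function on $T$. Let $\zeta$ be a smooth
function with compact support such that $e^{-2\varphi}$ is integrable on the
support of $\bar\partial\zeta$. Then there is a function $g$ with
$\bar\partial g=\bar\partial\zeta$ such that $|g|^2e^{-2\varphi}$ is
integrable for the Haar measure of $T$. This is H\"ormander's estimate
\cite[Th\'eor\`eme~5.1]{De} on the Stein manifold $T$, applied to the product
of $\bar\partial\zeta$ by an invariant holomorphic $n$-form.
\end{itemize}

\subsection{Main tool}

\begin{proposition}
\label{link:prop}
Let $\varphi$ be a log canonical potential on $T$ having $\{1\}$ as a center.
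Then $\Newt(\varphi)$ meets $x+\Lambda$ for each $x\in\bR^n$.
\end{proposition}

\begin{proof}
Choose $E$ with center $\{1\}$ and $\ord_E(\varphi)=A(E)$. Let $\gm$ be the
ideal of the point $1$, let $0<\eta<1$, and put
\[
 \varphi'=(1-\eta)\varphi+2\eta A(E)\log|\gm|.
\]
We have $\gamma_t(\varphi')\le1-\eta$ for $t\neq1$, while
$\gamma_1(\varphi')\ge1+\eta$. For $t\in T$, define $s=s(t)\in\bR^n$ by
$|\chi^u(t)|=e^{u\cdot s}$ for all $u\in\Lambda$. Choose a basis
$e_1,\dots,e_n$ of $\Lambda$ and set
\[
 \varphi''=\varphi'+\eta\log\big(1+|\chi^{e_1}|^2+\cdots+|\chi^{e_n}|^2\big)
   -x\cdot s.
\]
The second term is strictly plurisubharmonic and the third is pluriharmonic.
By (F1), $e^{-2\varphi''}$ is locally integrable on $T\setminus\{1\}$ but not
near $1$. Apply (F4) to $\varphi''$ and to a function $\zeta$ equal to $1$
near $1$. The resulting function $g$ is holomorphic near $1$, and so it must
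vanish at $1$. Thus $f=\zeta-g$ is a non-zero holomorphic function on $T$.

Let $P_\eta$ be the closed $C\eta$-neighborhood of $\Newt(\varphi)$, and let
$k(s)$ be the maximum of $(p-x)\cdot s$ for $p\in P_\eta$. If $C$ is large
enough, independently of $\eta$, then $\varphi''-k(s)$ is bounded above on
$T$. Hence $|f|^2e^{-2k(s)}$ is integrable. Let $\chi^u$ be a character which
occurs in the Laurent series of $f$. Parseval's formula on the fibers of the
map $s$ gives
\[
 \int_{\bR^n}e^{2u\cdot s-2k(s)}\,ds<\infty.
\]
If $x+u$ were outside of $P_\eta$, the exponent would be positive on a
non-empty open cone, which is impossible. So $P_\eta$ meets $x+\Lambda$ for
each $\eta$. As $x+\Lambda$ is closed and $\Newt(\varphi)$ is compact, the
result follows.
\end{proof}

\section{Extremal divisors}
\label{sec:ext}

For a finite subset $F$ of $\Lambda$, let $R(F)$ be the span of the characters
$\chi^u$ with $u\in F$. A basis of $R(F)$ is \emph{adapted} to a chain of
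subspaces if each of these is spanned by a part of the basis. Any two chains
have a common adapted basis \cite[Lemma~3.1]{AZ}. For a divisor $E$ over $T$,
we put
\[
 S_F(E)=\sum_{i\ge1}\dim\{f\in R(F)\,;\,\ord_E(f)\ge i\}.
\]
Each basis $\cB$ of $R(F)$ satisfies $\sum_{f\in\cB}\ord_E(f)\le S_F(E)$.
Equality holds if $\cB$ is adapted to the subspaces in the above sum, in which
case we say that it is \emph{adapted to $E$}.

In this section and the next, we fix a finite family $(F_j)_{j\in J}$ of
non-empty finite subsets of $\Lambda$.

\begin{definition}
For $c=(c_j)\in[0,\infty)^J$, we set
\[
 S_c(E)=\sum_{j\in J}c_jS_{F_j}(E),\qquad
 \sigma(c)=\sup_E\frac{S_c(E)}{A(E)}.
\]
A divisor $E$ over $T$ is \emph{extremal} for $c$ if $S_c(E)=\sigma(c)A(E)$.
\end{definition}

\begin{lemma}
\label{ext:lemma}
The function $\sigma$ is finite and continuous, and each $c$ admits an
extremal divisor. If $c'$ is close enough to $c$, then each divisor which is
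extremal for $c'$ is extremal for $c$.
\end{lemma}

\begin{proof}
The families $b=(\cB_j)$ of bases of the spaces $R(F_j)$ form an algebraic
variety. Let $g_{j,b}$ be the product of the elements of $\cB_j$. Given a
smooth irreducible locally closed subset $B$ of that variety, take a log
resolution of the function $\prod_jg_{j,b}(t)$ on $T\times B$. By generic
smoothness, for $b$ in a dense open subset of $B$, it restricts to a log
resolution of $\prod_jg_{j,b}$ on $T$, with the same multiplicities and log
discrepancies. By Noetherian induction, we may thus choose a log resolution
for each $b$ so that the tuples $\big(A(E),(\ord_E g_{j,b})_{j\in J}\big)$
attached to the components $E$ of the zero divisors form a finite set.

For each of these tuples, choose one divisor $E$ which realizes it. By (F1),
for any $b$, $c$ and $E'$, the ratio $\sum c_j\ord_{E'}(g_{j,b})/A(E')$ is
either $0$ or at most $S_c(E)/A(E)$ for one of the chosen divisors $E$. So
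$\sigma$ is the maximum of finitely many of the linear forms
$c\mapsto S_c(E)/A(E)$. This proves the first assertion.

Near $c$, only those of these forms which equal $\sigma$ at $c$ contribute to
the maximum. Thus, for $c'$ close to $c$, the point $c''=2c'-c$ lies in
$[0,\infty)^J$ and satisfies $2\sigma(c')=\sigma(c)+\sigma(c'')$. Since
$2S_{c'}=S_c+S_{c''}$, a divisor which is extremal for $c'$ is extremal for
both $c$ and $c''$.
\end{proof}

Suppose that $\sigma(c)>0$. Each choice of bases $\cB_j$ of the spaces
$R(F_j)$ gives a potential
\begin{equation}
\label{ext:eq:phi}
 \varphi=\frac1{\sigma(c)}\sum_{j\in J}c_j\sum_{f\in\cB_j}\log|f|
\end{equation}
with $\ord_E(\varphi)\le S_c(E)/\sigma(c)\le A(E)$ for all $E$. So $\varphi$
is log canonical, and each $E$ with $\ord_E(\varphi)=A(E)$ is extremal.
Conversely, this equality holds if $E$ is extremal and the bases are adapted
to $E$.

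\begin{proposition}
\label{ext:prop:torus}
Suppose that $\sigma(c)>0$. Among the centers of extremal divisors which
contain $1$, there is a smallest one for inclusion. It is equal to $G_W$ for
a non-zero rational subspace $W$.
\end{proposition}

\begin{proof}
The translations of $T$ preserve each $R(F_j)$, so they permute the centers of
extremal divisors. Choose such a center $G$ of least dimension, with $1\in G$,
and let $G'$ be any such center which contains $1$. Using bases adapted to the
two corresponding divisors, we get a potential \eqref{ext:eq:phi} having both
$G$ and $G'$ as centers. By (F3), each component of $G\cap G'$ is the center
of an extremal divisor. By the choice of $G$, this implies that
$G\subseteq G'$. Taking $G'=t^{-1}G$ with $t\in G$, we find $t^{-1}G=G$. So
$G$ is a closed irreducible subgroup of $T$, distinct from $T$.
\end{proof}

The next result descends from $T$ to $T_W$.

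\begin{proposition}
\label{ext:prop:descent}
Suppose that $\sigma(c)>0$ and that $G_W$ is the center of an extremal
divisor, for some non-zero rational subspace $W$. Then there is a divisor $E$
over $T_W$ with center $\{1\}$ such that $E\times G_W$ is extremal. Moreover,
\begin{equation}
\label{ext:eq:det}
 \sigma(c)\det(\Lambda_W)^{1/\dim W}
 \le\sum_{j\in J}c_j\,|F_j|\,\diam(\pi_WF_j).
\end{equation}
\end{proposition}

\begin{proof}
Let $E_1$ be extremal with center $G_W$. Choose a homomorphism
$\xi\colon\Lambda\to\bZ$ which vanishes on $\Lambda_W$ and separates the
finitely many cosets of $\Lambda_W$ that meet $\bigcup F_j$. For each $j$,
choose a basis $\cB_j$ adapted to $E_1$ and to the chain of subspaces
$R(\{u\in F_j\,;\,\xi(u)\ge i\})$ with $i\in\bZ$. For $f=\sum a_u\chi^u$ in
$\cB_j$ and $s\in\bC$, put
\[
 f_s=\sum_{a_u\neq0}s^{\xi(u)-i(f)}a_u\chi^u
 \quad\text{where}\quad i(f)=\min\{\xi(u)\,;\,a_u\neq0\}.
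\]
For each $s$, the functions $f_s$ with $f\in\cB_j$ form a basis of $R(F_j)$.
For $s=0$, this holds because $\cB_j$ is adapted to the second chain. Let
$\varphi_s$ be the corresponding potential \eqref{ext:eq:phi}. As $f_s$ tends
to $f_0\neq0$ locally uniformly, $\varphi_s$ tends to $\varphi_0$ in
$L^1_{\mathrm{loc}}$ when $s\to0$.

Let $\gm$ be the ideal of the point $1$ of $T_W$. It generates the ideal of
$G_W$ in $\bC[T]$. For $s\neq0$, the function $\varphi_s$ is, up to an
additive constant, the translate of $\varphi_1$ by the point
$u\mapsto s^{\xi(u)}$ of $G_W$. The corresponding translate of $E_1$ still has
center $G_W$, and it shows that
\begin{equation}
\label{ext:eq:gamma}
 \gamma_1\big((1-\eta)\varphi_s+2\eta A(E_1)\log|\gm|\big)\ge1+\eta
 \qquad(0<\eta<1).
\end{equation}
By (F2), this remains true for $s=0$.

Each $f_0$ is the product of a character by an element $\bar f$ of
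$\bC[T_W]$. Replacing each $f_0$ by $\bar f$ in $\varphi_0$, we obtain a
potential $\bar\varphi$ on $T_W$. It satisfies
$\ord_E(\bar\varphi)=\ord_{E\times G_W}(\varphi_0)$ for each divisor $E$ over
$T_W$, so it is log canonical. The product by $G_W$ of a log resolution on
$T_W$ is a log resolution on $T$. Thus, by (F1) and \eqref{ext:eq:gamma}, for
each $\eta$ there is a divisor $E$ over $T_W$, in a finite set independent of
$\eta$, such that
\[
 (1-\eta)\ord_E(\bar\varphi)+2\eta A(E_1)\ord_E(\gm)>A(E).
\]
Fix one $E$ which occurs for arbitrarily small $\eta$. Since
$\ord_E(\bar\varphi)\le A(E)$, we get $\ord_E(\gm)>0$ and
$\ord_E(\bar\varphi)=A(E)$. So $E$ has center $\{1\}$ and $E\times G_W$ is
extremal.

By Proposition~\ref{link:prop} applied to $\Lambda_W$, the polytope
$\Newt(\bar\varphi)$ meets each coset of $\Lambda_W$ in $W$. So its volume is
at least $\det(\Lambda_W)$, and its diameter is at least
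$\det(\Lambda_W)^{1/\dim W}$. For $f\in\cB_j$, the polytope $\Newt(\bar f)$ is
a translate of $\pi_W\Newt(f_0)$, so its diameter is at most
$\diam(\pi_WF_j)$. This gives \eqref{ext:eq:det}.
\end{proof}

\section{An inequality along a subtorus}
\label{sec:ineq}

Fix a rational subspace $W\neq\bR^n$ and put $d=d(W)$. A \emph{retraction} is
a map $\tau\colon\Lambda\to\Lambda_W$ such that $\tau(u+v)=\tau(u)+v$ for all
$u\in\Lambda$ and $v\in\Lambda_W$. It need not be additive, and this will
allow us to take it close to $\pi_W$.

List the points of $\bN^d=\{0,1,2,\dots\}^d$ as $\beta_1,\beta_2,\dots$ so
that the sums $\deg\beta_i$ of their coordinates are non-decreasing. Let $N_r$
be the number of points of degree less than $r$. For each integer $N\ge0$, put
\[
 g_d(N)=\deg\beta_1+\cdots+\deg\beta_N=\sum_{r\ge1}\max\{0,N-N_r\}.
\]

\begin{proposition}
\label{ineq:prop}
Let $c\in[0,\infty)^J$ with $\sigma(c)\le1$. Suppose either that $W=0$, or
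that there is a divisor $E$ over $T_W$ with center $\{1\}$ such that
$S_c(E\times G_W)=A(E)$. Then each retraction $\tau$ satisfies
\[
 \sum_{j\in J}c_j\sum_{v\in\Lambda_W}g_d\big(|F_j\cap\tau^{-1}(v)|\big)\le d.
\]
\end{proposition}

\begin{proof}
If $W=0$, then $\bC[T_W]=\bC$, and we agree that $\ord_E$ is the trivial
valuation and that $A(E)$ and all $S_F(E\times G_W)$ are $0$. The argument
below then covers both cases.

Write $T=T_W\times G_W$ and choose local coordinates $z_1,\dots,z_d$ on $G_W$
at $1$. Each $f\in\bC[T]$ has a Taylor expansion $\sum_\beta a_\beta z^\beta$
with $a_\beta\in\bC[T_W]$. For an integer $q\ge1$, the formula
\[
 \ord_{E_q}(f)=\min_\beta\big(q\ord_E(a_\beta)+\deg\beta\big)
\]
defines the monomial valuation with weights $(q,1,\dots,1)$ along
$E\times\{1\}$. It comes from a divisor $E_q$ over $T$ with $A(E_q)=qA(E)+d$
(see \cite[\S3 and \S5]{JM}). We claim that, for each finite
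$F\subset\Lambda$ and each large enough $q$,
\begin{equation}
\label{ineq:eq:claim}
 S_F(E_q)\ge qS_F(E\times G_W)+\sum_{v\in\Lambda_W}g_d(n_v)
 \quad\text{where}\quad n_v=|F\cap\tau^{-1}(v)|.
\end{equation}
The proposition follows from this, since $S_c(E_q)\le qA(E)+d$.

For $i\ge0$, put $\ga_i=\{f\in\bC[T_W]\,;\,\ord_E(f)\ge i\}$ and
$\Gamma_i=\ga_i/\ga_{i+1}$. For a finite subset $B$ of $\Lambda_W$, let
$\Gamma_i(B)$ be the image of $R(B)\cap\ga_i$ in $\Gamma_i$. This space
increases with $B$, and $\sum_i\dim\Gamma_i(B)=|B|$. It does not change when
$B$ is translated by a point $v$ of $\Lambda_W$, because $E$ has center
$\{1\}$ and so $\chi^v-1\in\ga_1$.

For $y\in\Lambda'$, the set $B_y=\tau(F\cap(y+\Lambda_W))$ is a translate of
$(F-y)\cap\Lambda_W$. By \eqref{link:eq:product}, the $i$-th graded piece of
$R(F)$ for the valuation $\ord_{E\times G_W}$ is therefore
\[
 U_i=\bigoplus_{y\in\Lambda'}\Gamma_i(B_y)\otimes\chi^y
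 \ \subseteq\ \Gamma_i\otimes\bC[G_W].
\]
We view its elements as functions on $G_W$ with values in $\Gamma_i$. Let
$U_{i,r}$ be the subspace of those which vanish to order at least $r$ at $1$.

Fix $r\ge1$ and put $B=\{v\,;\,n_v>N_r\}$. The functions in the subspace
$\bigoplus_y\Gamma_i(B_y\cap B)\otimes\chi^y$ of $U_i$ take their values in
$\Gamma_i(B)$. For them, vanishing to order $r$ at $1$ amounts to at most
$N_r\dim\Gamma_i(B)$ linear conditions. Since $\tau$ is injective on each
coset of $\Lambda_W$, summing over $i$ yields
\begin{equation}
\label{ineq:eq:count}
 \sum_i\dim U_{i,r}\ge\sum_y|B_y\cap B|-N_r|B|=\sum_v\max\{0,n_v-N_r\}.
\end{equation}

Choose a basis of each $U_i$ adapted to the subspaces $U_{i,r}$, and lift
these to a basis of $R(F)$. If $f=\sum a_\beta z^\beta$ lifts an element of
$U_{i,r}$, then all $a_\beta$ lie in $\ga_i$, and those with $\deg\beta<r$ lie
in $\ga_{i+1}$. So $\ord_{E_q}(f)\ge qi+r$ if $q\ge r$. For large $q$, we
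conclude that
\[
 S_F(E_q)\ge q\sum_i i\dim U_i+\sum_{r\ge1}\sum_i\dim U_{i,r}.
\]
The first sum is $S_F(E\times G_W)$, so \eqref{ineq:eq:claim} follows from
\eqref{ineq:eq:count}.
\end{proof}

\section{Proof of Theorem \ref{dr:thm:entropy}}
\label{sec:proof}

Choose $\rho$ with $2|X|+1\le\rho$. We will find a point $z$ with
$|z|\le\rho$, and so in a fixed finite subset of $x+\Lambda$. Thus it suffices
to treat $(1+\epsilon)X$ for each $\epsilon\in(0,1)$, and then to let
$\epsilon$ tend to $0$. This dilation adds $d(W)\log(1+\epsilon)$ to the left
side of \eqref{dr:eq:entropy}. We may therefore assume that $|X|\le\rho-1$ and
that \emph{all the inequalities \eqref{dr:eq:entropy} are strict}.

Let $\cW$ be the finite set of rational subspaces $W$ with
$\det(\Lambda_W)\le(2\rho)^{\dim W}$. It contains $0$. Choose $\eta\in(0,1)$
such that
\begin{equation}
\label{proof:eq:eta}
 \det(\Lambda_W)>(2\eta)^{\dim W}\qquad(W\in\cW,\ W\neq0).
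\end{equation}
Partition each $W\in\cW$ into congruent half-open cubes of diameter at most
$\eta$, and let $Z_W$ be the cube which contains $\pi_WX$. For
$\cS\subseteq\cW$, put $Z_\cS=(Z_W)_{W\in\cS}$. These random variables take
finitely many values.

Fix half-open fundamental parallelepipeds $P$ of $\Lambda$ and $P_W$ of
$\Lambda_W$. For an integer $m\ge1$, define $X_m\in\Lambda$ by $mX\in X_m+P$.
For $u\in\Lambda$, define $\tau_W(u)\in\Lambda_W$ by
$\pi_Wu\in\tau_W(u)+P_W$. Then $\tau_W$ is a retraction.

\begin{lemma}
\label{proof:lemma:entropy}
Let $W\in\cW$ with $W\neq\bR^n$, and let $\cS\subseteq\cW$ consist of
subspaces of $W$. For each large enough $m$, we have
\[
 H\big(X_m\mid\tau_W(X_m),Z_\cS\big)>d(W)\big(1+\log(m+1)\big).
\]
\end{lemma}

\begin{proof}
Put $Y_m=\tau_W(X_m)$ and $k=\dim W$. The left side is at least
\[
 H(X_m)-H(Y_m)-H(Z_\cS\mid Y_m).
\]
Given $X_m$, the point $mX$ lies in a set of volume $\det(\Lambda)$. Hence
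\[
 H(X_m)\ge h(X)+n\log m-\log\det(\Lambda).
\]
Let $V$ be uniform on $P_W$ and independent of $X$. Since $Y_m-m\pi_WX$ is
bounded independently of $m$, the vectors $(Y_m+V)/m$ converge uniformly to
$\pi_WX$. Their entropy is $H(Y_m)+\log\det(\Lambda_W)-k\log m$. Entropy is
upper semicontinuous for the weak convergence of probability measures on a
compact set, so
\[
 H(Y_m)\le h(\pi_WX)+k\log m-\log\det(\Lambda_W)+o(1).
\]
For a non-zero $W'\in\cS$, the vector $\pi_{W'}X=\pi_{W'}\pi_WX$ has a
density. Thus, with probability tending to $1$, the cube $Z_{W'}$ is the one
which contains $\pi_{W'}(Y_m/m)$. By Fano's inequality, $H(Z_\cS\mid Y_m)$
tends to $0$. Altogether, the left side is at least
\[
 d(W)\log m+h(X)-h(\pi_WX)-\log\det(\Lambda/W)-o(1),
\]
and we conclude because \eqref{dr:eq:entropy} is strict.
\end{proof}

We now fix $m$ so large that the lemma applies to all pairs $(W,\cS)$ as
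above, and that $|X_m/m-X|\le\eta/2$.

For each $\cS\subseteq\cW$ and each value $\omega$ of $Z_\cS$, consider the
function
\[
 p_{\cS,\omega}(u)=\bP(X_m=u,\ Z_\cS=\omega)\qquad(u\in\Lambda).
\]
It is a linear combination, with positive coefficients, of the indicator
functions of its distinct non-empty level sets $\{p_{\cS,\omega}>t\}$ with
$t\ge0$. Let $(F_j)_{j\in J}$ be the family of all these level sets, for all
pairs $(\cS,\omega)$. Each index $j$ thus comes with a pair
$(\cS_j,\omega_j)$ and a coefficient $a_j>0$, and
\begin{equation}
\label{proof:eq:layers}
 p_{\cS,\omega}=\sum_{(\cS_j,\omega_j)=(\cS,\omega)}a_j\mathbf{1}_{F_j}.
\end{equation}
By the choice of $m$, each $F_j$ lies in the ball of radius $m\rho$ about
$0$, and
\begin{equation}
\label{proof:eq:thin}
 \diam(\pi_WF_j)\le2m\eta\qquad\text{if $W\in\cS_j$.}
\end{equation}

Let $\Sigma$ be the simplex of all $\lambda\in[0,1]^\cW$ with
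$\sum\lambda_W=1$. For $\lambda\in\Sigma$, let $Q_\lambda$ be the law of a
random subset of $\cW$ which contains each $W$ independently with probability
$\min\{1,|\cW|\lambda_W\}$. We define weights $c(\lambda)$, continuous in
$\lambda$, by
\[
 c_j(\lambda)=Q_\lambda(\cS_j)\,a_j/m\qquad(j\in J).
\]
By \eqref{proof:eq:layers}, each function $\phi$ on $\Lambda$ satisfies
\begin{equation}
\label{proof:eq:mean}
 m\sum_{j\in J}c_j(\lambda)\sum_{u\in F_j}\phi(u)=\bE\,\phi(X_m).
\end{equation}
In particular, $\sum c_j(\lambda)|F_j|=1/m$.

\begin{lemma}
\label{proof:lemma:fixed}
There exist $\lambda\in\Sigma$ and $W\in\cW$ with the following properties:
\begin{itemize}
\item[(i)] $\sigma(c(\lambda))\le1$;
\item[(ii)] each $W'\in\cW$ with $\lambda_{W'}>0$ is contained in $W$;
\item[(iii)] if $W\neq0$, then $\sigma(c(\lambda))=1$ and $G_W$ is the center
of a divisor which is extremal for $c(\lambda)$.
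\end{itemize}
\end{lemma}

\begin{proof}
Let $C_0$ be the set of $\lambda\in\Sigma$ with $\sigma(c(\lambda))\le1$. For
a non-zero rational subspace $W$, let $C_W$ be the set of $\lambda\in\Sigma$
such that $\sigma(c(\lambda))\ge1$ and $G_W$ is the center of a divisor which
is extremal for $c(\lambda)$. These sets are closed by Lemma~\ref{ext:lemma},
and they cover $\Sigma$ by Proposition~\ref{ext:prop:torus}.

Suppose that $\lambda\in C_W$ with $W\neq0$. Then \eqref{ext:eq:det} gives
$\det(\Lambda_W)^{1/\dim W}\le2\rho$, so $W\in\cW$. Moreover,
\begin{equation}
\label{proof:eq:small}
 \lambda_W<1/|\cW|.
\end{equation}
Otherwise, we would have $W\in\cS_j$ whenever $c_j(\lambda)>0$, and then
\eqref{ext:eq:det} and \eqref{proof:eq:thin} would contradict
\eqref{proof:eq:eta}.

To each $\lambda\in\Sigma$, attach the face of $\Sigma$ whose vertices are
indexed by the $W\in\cW$ with $\lambda\in C_W$. This correspondence has
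non-empty convex values and a closed graph. By Kakutani's theorem, it has a
fixed point $\lambda$. This means that $\lambda\in C_{W'}$ whenever
$\lambda_{W'}>0$. Some coordinate of $\lambda$ is at least $1/|\cW|$, and by
\eqref{proof:eq:small} it can only be $\lambda_0$. So $\lambda\in C_0$, which
is (i).

If $\lambda_0=1$, we take $W=0$. Otherwise, $\lambda$ lies in some $C_{W'}$
with $W'\neq0$, so $\sigma(c(\lambda))=1$. We then take for $W$ the subspace
given by Proposition~\ref{ext:prop:torus}. As $\lambda\in C_W$, it belongs to
$\cW$ and satisfies (iii). For each $W'\neq0$ with $\lambda_{W'}>0$, the
minimality of $G_W$ gives $G_W\subseteq G_{W'}$, and (ii) follows.
\end{proof}

\begin{lemma}
\label{proof:lemma:point}
In Lemma~\ref{proof:lemma:fixed}, we have $W=\bR^n$.
\end{lemma}

\begin{proof}
Suppose that $d=d(W)\ge1$, and write $\tau=\tau_W$. By (i), (iii) and
Proposition~\ref{ext:prop:descent}, we may apply Proposition~\ref{ineq:prop}
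to $c(\lambda)$. The sum that it bounds is an average with respect to
$Q_\lambda$. So there exists $\cS$ with $Q_\lambda(\cS)>0$ and
\begin{equation}
\label{proof:eq:md}
 \sum_{\cS_j=\cS}a_j\sum_{v\in\Lambda_W}g_d\big(|F_j\cap\tau^{-1}(v)|\big)
 \le md.
\end{equation}
By (ii), all members of $\cS$ are contained in $W$.

For each $\omega$ and $v$, list the points $u$ of $\tau^{-1}(v)$ with
$p_{\cS,\omega}(u)>0$ by non-increasing values of $p_{\cS,\omega}$, and put
$\beta(\omega,u)=\beta_i$ if $u$ comes in position $i$. Each level set of
$p_{\cS,\omega}$ meets $\tau^{-1}(v)$ in an initial segment of this list. By
\eqref{proof:eq:layers}, the left side of \eqref{proof:eq:md} is therefore
\[
 \sum_{\cS_j=\cS}a_j\sum_{u\in F_j}\deg\beta(\omega_j,u)=\bE\deg B
 \quad\text{where}\quad B=\beta(Z_\cS,X_m)\in\bN^d.
\]
Among the random points of $\bN^d$ with mean degree at most $md$, the entropy
is largest for independent geometric coordinates of mean $m$. Thus
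\[
 H(B)\le d\big((m+1)\log(m+1)-m\log m\big)\le d\big(1+\log(m+1)\big).
\]
On the other hand, $X_m$ is determined by $B$, $\tau(X_m)$ and $Z_\cS$. So
$H(X_m\mid\tau(X_m),Z_\cS)\le H(B)$, in contradiction with
Lemma~\ref{proof:lemma:entropy}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{dr:thm:entropy}}]
The last two lemmas provide weights $c=c(\lambda)$ with $\sigma(c)=1$ and an
extremal divisor $E$ with center $\{1\}$. For each $j$, list the points
$u_{j,1},u_{j,2},\dots$ of $F_j$ by non-decreasing values of $\Phi(u/m)$.
Choose a basis of $R(F_j)$ adapted to $E$ and to the chain of subspaces
$R(\{u_{j,1},\dots,u_{j,i}\})$, and number it so that its $i$-th element
$f_{j,i}$ lies in the $i$-th subspace. As $\Phi$ is convex, we have
$\Phi(p/m)\le\Phi(u_{j,i}/m)$ for each $p\in\Newt(f_{j,i})$.

The potential \eqref{ext:eq:phi} attached to these bases has $\{1\}$ as a
center. By Proposition~\ref{link:prop}, the set $x+\Lambda$ contains a point
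\[
 z=\sum_{j,i}mc_j\,\frac{p_{j,i}}{m}
 \quad\text{with}\quad p_{j,i}\in\Newt(f_{j,i}).
\]
By \eqref{proof:eq:mean}, this is a convex combination. Hence $|z|\le\rho$
and
\[
 \Phi(z)\le\sum_{j,i}mc_j\,\Phi(u_{j,i}/m)=\bE\,\Phi(X_m/m).
\]
As $m$ tends to infinity, the right side tends to $\bE\,\Phi(X)$, while $z$
stays in a finite set. This proves the theorem.
\end{proof}

\section{Proofs of Theorems \ref{dr:thm:Fisher}, \ref{dr:thm:cube} and
\ref{dr:thm:Kr}}
\label{sec:other}

\begin{proof}[\textbf{Proof of Theorem \ref{dr:thm:Fisher}}]
We use Stam's inequality (see \cite{Ca}): a regular random vector in dimension
$d$, with density $\psi^2$, has entropy at least $(d/2)\log(2\pi ed/\mathcal{J})$,
where $\mathcal{J}=4\int|\nabla\psi|^2$.

Let $W\neq\bR^n$ be rational and let $d=d(W)$. The difference
$h(X)-h(\pi_WX)$ is the mean entropy of the conditional laws of $X$ on the
translates of $W^\perp$. If $\psi^2$ is the density of $X$, the mean of
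$\mathcal{J}$ over these laws is the sum of $4\int(\partial_\theta\psi)^2$ for
$\theta$ in an orthonormal basis of $W^\perp$. So it is at most $d\,I(X)$.
Since $-\log$ is convex, we obtain
\[
 h(X)-h(\pi_WX)\ge\frac d2\log\frac{2\pi e}{I(X)}
 \ge d+d\log\Delta(\Lambda)\ge d+\log\det(\Lambda/W).
\]
Thus Theorem~\ref{dr:thm:entropy} applies.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{dr:thm:cube}}]
We may assume that $\Delta(\Lambda)=1$. Let $U$ be the span of $\Lambda$, let
$K=U\cap[-\kappa,\kappa]^n$, and put $a=\pi/(2\kappa)$. Let $X$ be the random
vector in $U$ with density $\psi^2$, where $\psi(t)$ is proportional to
$\prod_i\cos(at_i)$ on $K$ and is $0$ outside of $K$. As $\psi$ vanishes on
the boundary of $K$ in $U$, this vector is regular. For a unit vector
$\theta\in U$, an integration by parts gives
\[
 4\int_K(\partial_\theta\psi)^2
 =-\int_K\psi^2\,\partial_\theta^2\log(\psi^2)
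 =2a^2\sum_{i=1}^n\theta_i^2\ \bE\,\frac1{\cos^2(aX_i)},
\]
where $X_i$ now denotes the $i$-th coordinate of $X$.

Each of these expectations is at most $2$. This is clear if the $i$-th
coordinate vanishes on $U$. Otherwise, $X_i$ has density $\cos^2(as)g(s)$ on
$(-\kappa,\kappa)$, where $g$ is even and, by Pr\'ekopa's theorem,
log-concave. Both $g$ and $\cos^2(as)$ are then non-increasing on
$[0,\kappa)$. By Chebyshev's integral inequality, the expectation is
\[
 \int_{-\kappa}^{\kappa}g(s)\,ds
 \le2\int_{-\kappa}^{\kappa}\cos^2(as)g(s)\,ds=2.
\]

Thus $I(X)\le4a^2=2\pi/e$. We apply Theorem~\ref{dr:thm:Fisher} in $U$, taking
for $\Phi$ the distance to $K$. Since $\bE\,\Phi(X)=0$, the set $x+\Lambda$
meets $K$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{dr:thm:Kr}}]
Let $\Lambda$ be the lattice in $\bR^{\ell+n}$ formed by the points with
coordinates
\[
 \delta_jx_j\quad(1\le j\le\ell),\qquad
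 M_i\Big(p_i+\sum_j\theta_{ij}x_j\Big)\quad(1\le i\le n),
\]
where $x\in\bZ^\ell$ and $p\in\bZ^n$. Its dual consists of the points with
coordinates
\[
 \delta_j^{-1}\Big(q_j-\sum_i\theta_{ij}y_i\Big)\quad(1\le j\le\ell),\qquad
 M_i^{-1}y_i\quad(1\le i\le n),
\]
where $q\in\bZ^\ell$ and $y\in\bZ^n$. If such a point lies in
$(-1,1)^{\ell+n}$, then $y=0$ by hypothesis, and so $q=0$ because each
$\delta_j$ is at most $1$. By Vaaler's theorem \cite{Va}, this cube meets each
subspace of dimension $k$ in a set of volume at least $2^k$. Minkowski's
convex body theorem then shows that each sublattice of $\Lambda^*$ has
determinant at least $1$. Thus $\Delta(\Lambda)\le1$, and it remains to apply
Theorem~\ref{dr:thm:cube} to the point with coordinates $\delta_j\alpha_j$ and
$M_i\beta_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dr:cor}]
Put $M_i=\kappa/\epsilon_i$. Choose $s>0$ so small that $s\delta\le1$ and that
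$s|y\cdot\lambda|\le1/2$ whenever $|y_i|<M_i$ for all $i$. Apply
Theorem~\ref{dr:thm:Kr} with $\ell=1$, $\theta_{i1}=s\lambda_i$ and
$\delta_1=s\delta$, choosing $\alpha_1$ so that $s\alpha_1$ is the midpoint of
the interval. Then $t=sx_1$ has the required properties.
\end{proof}

\section{Final remarks}
\label{sec:fin}

The coefficient $1$ of $d(W)$ in \eqref{dr:eq:entropy} cannot be lowered, even
for $\Lambda=\bZ$. Indeed, an exponential law of mean $a$ has entropy
$1+\log a$. By truncation, for each $\gamma<1$ there is a bounded $X\ge0$ with
$h(X)\ge\gamma$ and $\bE X<1$. Choose $x$ with $\bE X<x<1$, and put
$\Phi(t)=\max\{t,-t/(1-x)\}$. Then $\Phi(z)\ge x>\bE\,\Phi(X)$ for each
$z\in x+\bZ$.

Next, let $G$ be a standard Gaussian vector in $\bR^n$. Smooth truncations of
its density give regular vectors $X$ with $I(X)$ tending to $1$. So, for each
lattice $\Lambda$ of rank $n$ and each norm $N$ on $\bR^n$,
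Theorem~\ref{dr:thm:Fisher} yields
\[
 \max_{x\in\bR^n}\ \min_{u\in\Lambda}N(x-u)
 \le\sqrt{\frac{e}{2\pi}}\ \Delta(\Lambda)\ \bE\,N(G).
\]
This gives back the Gaussian bound of \cite{LRR} for norms, with an explicit
constant. For $\Lambda=\bZ$ and the absolute value, the left side is $1/2$
while $\bE\,|G|=\sqrt{2/\pi}$. Hence the number $2\pi/e=2.31\ldots$ in
Theorem~\ref{dr:thm:Fisher} cannot be replaced by one larger than
$8/\pi=2.54\ldots$

Finally, the rotation of $\bZ^2$ by the angle $\pi/4$ shows that the best
constant in Theorem~\ref{dr:thm:cube} lies between $1/\sqrt2$ and $\kappa$.
We do not know its value.

\end{document}
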